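\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Cor}[Teo]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Rem}[Teo]{Remark}
\newtheorem{Ex}[Teo]{Example}
\newtheorem{Notation}[Teo]{Notation}

\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fpt}{\operatorname{fpt}}
\newcommand{\init}{\operatorname{in}}
\newcommand{\ulim}{\operatorname{ulim}}

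\begin{document}
\title{The order type of the set of $F$-pure thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order type of the set of $F$-pure thresholds of hypersurfaces in
$n$-dimensional regular local rings of characteristic $p$. For every $p$ and $n$, this set,
read in decreasing order, is isomorphic to the ordinal $\omega^{\omega^{n-1}}$. The same is
true for polynomials over $\FF_p$, for arbitrary ideals, and for the $F$-jumping numbers that
are detected modulo a fixed power of the maximal ideal. The corresponding ordinal for log
canonical thresholds is $\omega^n$, because passing to accumulation points lowers the dimension
by one. In characteristic $p$ and dimension at least two, the set of accumulation points is
homeomorphic to the closure of the original set. The upper bound comes from an ordinal
invariant of the flag of test ideals. The lower bound comes from automorphisms of the perfect
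closure of a power series ring.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The goal of this paper is to describe how $F$-pure thresholds accumulate when the dimension and
the characteristic are fixed. The $F$-pure threshold of Takagi and Watanabe \cite{TW} is the
first jumping number of the test ideals of Hara and Yoshida \cite{HY}, and it plays the role of
the log canonical threshold in positive characteristic. Blickle, Musta\c{t}\u{a} and Smith
\cite{BMS-Hyp} used certain $D$-modules, $M_\alpha$, to prove that the $F$-jumping numbers of a
hypersurface are discrete and rational. N\'u\~nez-Betancourt and P\'erez \cite{NP} then showed
that $\alpha=\frac{r}{p^e-1}$ is an $F$-jumping number exactly when $M_\alpha$ is not simple.
These results concern a single hypersurface. We study how the minimal root of $M_\alpha$ behaves
when the hypersurface varies, and we use this to identify the set of all $F$-pure thresholds as
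an ordered set.

\subsection{Accumulation points}

We fix a prime $p$ and an integer $n\geq 1$. We consider three sets of positive rational numbers,
$\cP_n\subset\cT_n\subset\cJ_{n,s}$, where $s\geq 1$:
\begin{itemize}
\item $\cP_n$ consists of the $F$-pure thresholds at the origin of the nonzero polynomials in
$\FF_p[x_1,\ldots,x_n]$ without constant term;
\item $\cT_n$ consists of the numbers $\fpt(f)$, where $0\neq f\in\fm$;
\item $\cJ_{n,s}$ consists of the $F$-thresholds $c^J(\fa)$, where $0\neq\fa\subset\fm$ and
$\fm^s\subset J\subset\fm$.
\end{itemize}
Here $(R,\fm)$ runs through all regular local rings of dimension $n$ and characteristic $p$.
Thus, $\cJ_{n,1}$ is the set of $F$-pure thresholds of ideals, and every $F$-jumping number in
such a ring belongs to $\cJ_{n,s}$ for some $s$. For a set $T\subset\RR$, we write $T^{(\beta)}$
for the result of taking accumulation points $\beta$ times, where $\beta$ is any ordinal
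(see Section \ref{SecOrd}).

In characteristic zero, the log canonical thresholds of hypersurfaces in smooth $n$-folds satisfy
the ascending chain condition, and their positive accumulation points are the thresholds in
dimension $n-1$ other than $1$. This is due to de Fernex, Ein, Koll\'ar and Musta\c{t}\u{a}
\cite{dFM,Kol,dFEM}; see \cite{HMX} for singular varieties. Consequently, only the point $0$ is
left after $n$ steps, and these thresholds have order type $\omega^n$.

Blickle, Musta\c{t}\u{a} and Smith proved that $\cT_n\cup\{0\}$ is closed. They conjectured that it
satisfies the ascending chain condition, and that its accumulation points come from dimension
$n-1$ \cite{BMS-Hyp}. Sato proved the first conjecture \cite{SatoACC}. He also showed that the
second one fails for $n=2$, although it holds for accumulation points whose denominator is prime
to $p$ \cite{SatoAcc}. This left open what should replace the second conjecture. To our knowledge,
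it was not known whether the process of taking accumulation points is finite, even for plane
curves. Our main theorem gives the exact length of this process.

\begin{Teo}\label{MainType}
Let $T$ be any of the sets $\cP_n$, $\cT_n$ or $\cJ_{n,s}$. Then
$$T^{(\omega^{n-1})}=\{0\},$$
and $T$, with the decreasing order, is well ordered of type $\omega^{\omega^{n-1}}$.
\end{Teo}

In particular, the order type does not depend on $p$, and it determines $n$. The $F$-pure
thresholds of plane curves have type $\omega^\omega$, so they have accumulation points of every
finite order. Example \ref{ExCurves} exhibits these points by a closed formula.

\subsection{Flags of test ideals}

The upper bound in Theorem \ref{MainType} is proved in Section \ref{SecFlags}. The starting point is
the operator $I\mapsto (I^{[p^e]}:f^r)$, which is used in \cite{NP} to construct $F$-jumping ideals.
Its fixed ideals correspond to the $F^e$-submodules of $M_\alpha$ \cite{Lyu,NP}. We show that a
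non-containment for the minimal root, $\tau(f^{\alpha-\epsilon})$, can be certified by an
$\fm$-primary ideal that this operator sends into itself (Lemma \ref{Certificate}). Such a
certificate involves only finitely many coefficients of $f$, so it survives small perturbations.
As a result, the initial ideals of all the test ideals can only grow when an ideal is perturbed.
We measure this growth by an ordinal $\rho(\fa)<\omega^{n-1}$, which bounds the order of accumulation
(Theorem \ref{UpperBound}).

Several ingredients have precedents. Limits through ultraproducts were used for thresholds in
\cite{dFM,BMS-Hyp}. Proposition \ref{Semicontinuity} is closely related to the main theorem of
\cite{SatoACC}; our proof is different, and it recovers Sato's ascending chain condition for regular
rings. The fact that a bound on the number of $F$-jumping numbers bounds their denominators goes back
to \cite{BMS-MMJ}, and it was applied to perturbations of isolated singularities in \cite{HNW}.
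Ordinal measures of monomial ideals are studied in \cite{AP}.

\subsection{Thresholds of transfinite order}

The lower bound is proved in Section \ref{SecLower}. If $Q$ is a power of $p$, then $z^a+y^Q$ is a
coordinate of the perfect closure of $K[[z,y]]$, and it is close to $z^a$ when $Q$ is large. Hence, a
power of a coordinate can be approximated by lower powers of other coordinates, and the approximation
can be repeated. We show that the $F$-pure threshold changes at every step. Nesting this construction
in $n$ variables produces accumulation of every order less than $\omega^{n-1}$. The computations
concatenate base $p$ expansions, in the spirit of Hern\'andez's work on diagonal hypersurfaces
\cite{Her}.

\subsection{Further consequences}

Theorem \ref{MainType} shows that the accumulation conjecture cannot be repaired by taking
accumulation points repeatedly: for $n\geq 2$ and $\beta<\omega^{n-1}$, the set $\cT_n^{(\beta)}$ is
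homeomorphic to the closure of $\cT_n$ (Corollary \ref{SelfSimilar}). In addition, accumulation of high
order is not confined to a neighborhood of $0$.

\begin{Teo}\label{MainPoints}
Let $1\leq d<n$, and let $t<1$ be an element of $\cT_d$ whose denominator is prime to $p$. Then
$$t\in\cT_n^{(\omega^{n-d-1})}.$$
\end{Teo}

For instance, if $p$ is odd, then $\frac12$ is an accumulation point of infinite order of $\cT_3$.

\section{Preliminaries}\label{SecPre}

We collect here the facts on $F$-thresholds, test ideals, initial exponents and ordinals that are
used later. The letters $q$ and $Q$ always denote powers of $p$, and $0\in\NN$.

\subsection{$F$-thresholds}\label{SecFT}

Let $(R,\fm)$ be a regular local ring of characteristic $p$, let $\fa\subset\fm$ be an ideal, and let
$J$ be an $\fm$-primary ideal. Following \cite{MTW}, we set
$$
\nu^J_\fa(q)=\max\{r\in\NN\mid \fa^r\not\subset J^{[q]}\}
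\quad\hbox{and}\quad
c^J(\fa)=\lim_{q\to\infty}\frac{\nu^J_\fa(q)}{q}.
$$
The $F$-pure threshold is $\fpt(\fa)=c^\fm(\fa)$. We have $c^J(\fa)>0$ if and only if $\fa\neq0$. If
$\fa$ is generated by $\mu$ elements, then
\begin{equation}\label{EqNu}
\frac{\nu^J_\fa(q)}{q}\leq c^J(\fa)\leq\frac{\nu^J_\fa(q)+\mu}{q}.
\end{equation}
The first inequality follows from the flatness of Frobenius. The second one follows from the
containments $\fa^{Q(\nu+\mu)}\subset(\fa^{\nu+1})^{[Q]}$.

\begin{Def}
We say that $\fa$ is a \emph{standard ideal} if it is a nonzero ideal of $K[[x_1,\ldots,x_n]]$, for some
perfect field $K$ of characteristic $p$, and it is generated by $n$ elements of the maximal ideal.
\end{Def}

\begin{Rem}\label{RemStandard}
Every element of $\cJ_{n,s}$ has the form $c^J(\fa)$ with $\fa$ standard and $\fm^s\subset J\subset \fm$.
Indeed, if $R$ has dimension $n$, there is a flat local map $R\to K[[x_1,\ldots,x_n]]$, with $K$
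algebraically closed, such that $\fm$ generates the maximal ideal. This extension does not change
$\nu^J_\fa(q)$. We may then replace $\fa$ by a reduction $\fb$ with $n$ generators, because
$\fa^{r+k}\subset\fb^r\subset\fa^r$ for a fixed $k$ and all $r$. Taking $q=1$ in (\ref{EqNu}), we see that
$\cJ_{n,s}$ is bounded.
\end{Rem}

\subsection{Generalized test ideals}\label{SecGTI}

Let $R$ be an $F$-finite regular domain. For an ideal $I$, there is a smallest ideal $I^{[1/q]}$ such that
$I\subset (I^{[1/q]})^{[q]}$. The test ideal of a nonzero ideal $\fa$ with exponent $\lambda\geq0$ is
$\tau(\fa^\lambda)=(\fa^{\lceil\lambda q\rceil})^{[1/q]}$ for $q\gg0$ \cite{BMS-MMJ}. A number $\lambda>0$
is an $F$-jumping number if $\tau(\fa^{\lambda'})\neq\tau(\fa^\lambda)$ for all $\lambda'<\lambda$. We use
the following properties. The first four are in \cite[Section 2]{BMS-MMJ} or are immediate from the
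definition, and the last one is \cite[Theorem B]{ST}.
\begin{itemize}
\item[(T1)] The ideals $\tau(\fa^\lambda)$ are nonzero, decrease with $\lambda$, and commute with
localization. Moreover, $\tau(\fa^0)=R$, and $\tau(\fa^{\lambda})=\tau(\fa^{\lambda+\epsilon})$ for
$0<\epsilon\ll1$.
\item[(T2)] $\tau(\fa^{\lambda/q})=\tau(\fa^\lambda)^{[1/q]}$.
\item[(T3)] $\fa\,\tau(\fa^{\lambda-1})\subset\tau(\fa^{\lambda})$ for $\lambda\geq1$. Equality holds if
$\fa$ is generated by at most $\lambda$ elements (Skoda's Theorem).
\item[(T4)] If $(R,\fm)$ is local, $\fa\subset \fm$ and $J$ is $\fm$-primary, then $c^J(\fa)$ is the least
$\lambda$ such that $\tau(\fa^\lambda)\subset J$. In particular, it is an $F$-jumping number.
\item[(T5)] The $F$-jumping numbers of $\fa$ are rational, and only finitely many of them lie in any
bounded interval.
\end{itemize}
For $\alpha>0$, we write $\tau(\fa^{\alpha-\epsilon})$ for the common value of $\tau(\fa^\lambda)$ when
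$\lambda$ is slightly smaller than $\alpha$.

\subsection{Initial exponents}\label{SecIn}

We order $\NN^n$ by total degree, and we break ties lexicographically. For a nonzero
$g\in K[[x_1,\ldots,x_n]]$, let $\init(g)\in\NN^n$ be the least exponent that appears in $g$. For an ideal
$I$, let $\init(I)=\{\init(g)\mid 0\neq g\in I\}$. This is an \emph{upper set}, that is,
$\init(I)+\NN^n=\init(I)$. By Dickson's Lemma, an upper set is generated by finitely many elements.

We say that $E\subset\NN^n$ is \emph{$j$-small} if the number of its elements of degree less than $N$ is
$O(N^{j-1})$. Thus, $0$-small means empty and $1$-small means finite. The complement of a nonempty upper
set is $n$-small.

\begin{Rem}\label{RemSmall}
Let $I'\subset I$ be ideals. The number of elements of $\init(I)\setminus\init(I')$ of degree less than $N$
is the length of
$$(I+\fm^N)/(I'+\fm^N)\cong I/(I'+I\cap\fm^N).$$
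By the Artin--Rees Lemma, this length grows like the Hilbert--Samuel function of $I/I'$. Hence,
$\init(I)\setminus\init(I')$ is $j$-small if and only if $\dim(I/I')<j$. Here the zero module has
dimension $-1$.
\end{Rem}

\subsection{Derived sets and ordinals}\label{SecOrd}

Let $T\subset\RR$. We define $T^{(0)}$ as the closure of $T$, and $T^{(\beta+1)}$ as the set of
accumulation points of $T^{(\beta)}$. If $\beta$ is a limit ordinal, we set
$T^{(\beta)}=\bigcap_{\gamma<\beta}T^{(\gamma)}$.

\begin{Lemma}\label{OrderType}
Let $T$ be a bounded set of positive real numbers whose closure has no strictly increasing sequence.
Suppose that $T^{(\delta)}=\{0\}$ for an ordinal $\delta>0$. Then $T$, with the decreasing order, has type
$\omega^\delta$, and its closure is homeomorphic to the interval of ordinals $[0,\omega^\delta]$.
\end{Lemma}
\begin{proof}
The closure of $T$ is compact, so its topology is the order topology. Therefore, it is homeomorphic to an
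interval of ordinals $[0,\gamma]$, by an order-reversing map that sends the real number $0$ to $\gamma$.
The $\delta$-th derived set of $[0,\gamma]$ consists of its elements of the form $\omega^\delta\cdot\xi$
with $\xi\geq1$. Hence, $\gamma=\omega^\delta$. The set $T$ contains every isolated point of its closure.
Thus, it corresponds to a subset of $[0,\omega^\delta)$ that contains all the successor ordinals, and such
a subset has type $\omega^\delta$.
\end{proof}

\section{Flags of test ideals}\label{SecFlags}

In this section we prove that no positive number belongs to $\cJ_{n,s}^{(\omega^{n-1})}$.

\subsection{A finite certificate}

\begin{Notation}\label{NotAlpha}
In this subsection, $\fa\subset R=K[[x_1,\ldots,x_n]]$ is a standard ideal, and $\alpha=\frac{r}{q-1}$,
where $r\in\NN$ and $\alpha>n$. We set
$$
\sigma=\tau(\fa^{\alpha-\epsilon}),\qquad
\varphi(I)=(\fa^rI)^{[1/q]},\qquad
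\psi(I)=(I^{[q]}:\fa^r).
$$
\end{Notation}

Both operators preserve containments, and
\begin{equation}\label{EqAdj}
\varphi(I)\subset J\quad\hbox{if and only if}\quad I\subset\psi(J).
\end{equation}
It follows from (\ref{EqAdj}) that $\psi$ commutes with arbitrary intersections.

\begin{Lemma}\label{StableImage}
We have $\sigma=\varphi^k(R)$ for $k\gg0$. In particular, $\varphi(\sigma)=\sigma$.
\end{Lemma}
\begin{proof}
Let $h(\lambda)=(\lambda+r)/q$. By (T2) and (T3), we have
$\varphi(\tau(\fa^\lambda))\subset\tau(\fa^{h(\lambda)})$, with equality if $\lambda\geq n$. The sequences
$h^k(0)$ and $h^k(n)$ increase strictly to $\alpha$. Therefore,
$$
\tau(\fa^{h^k(n)})=\varphi^k(\tau(\fa^n))\subset\varphi^k(R)\subset\tau(\fa^{h^k(0)}),
$$
and both ends are equal to $\sigma$ for $k\gg0$.
\end{proof}

\begin{Lemma}\label{Certificate}
Let $I$ be an ideal such that $\varphi(I)\subset I$. The following are equivalent:
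\begin{itemize}
\item[\rm{(i)}] $\sigma\not\subset I$;
\item[\rm{(ii)}] there is an $\fm$-primary ideal $J\supset I$ such that $\psi(J)\subset J$.
\end{itemize}
\end{Lemma}
\begin{proof}
Assume (ii). If $\sigma\subset I$, then $\varphi^k(R)\subset J$ for some $k$ by Lemma \ref{StableImage}.
This gives $R\subset\psi^k(J)\subset J$, which is a contradiction.

Assume (i). We may enlarge $I$ so that it is maximal among the ideals that are stable under $\varphi$ and
do not contain $\sigma$. We have $\varphi(\psi(I))\subset I\subset\psi(I)$. In addition,
$\sigma\not\subset\psi(I)$, because $\varphi(\sigma)=\sigma\not\subset I$. Hence, $\psi(I)=I$ by maximality.

By Krull's Intersection Theorem, there is an $N$ such that $J_0=I+\fm^N$ does not contain $\sigma$. The
ideal $I'=\bigcap_{k\geq0}\psi^k(J_0)$ contains $I$ and does not contain $\sigma$. It is stable under
$\varphi$, because $I'\subset\bigcap_{k\geq1}\psi^k(J_0)=\psi(I')$. Thus, $I'=I$, and
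$$
\bigcap_{k\geq1}\psi^k(J_0)=\psi(I)=I.
$$
Let $L_0=R$, and let $L_k=\psi(J_0)\cap\cdots\cap\psi^k(J_0)$ for $k\geq 1$. These ideals decrease, and their
intersection is $I$. Since $R/I$ is complete, Chevalley's Lemma \cite[Lemma 7]{Che} gives a $k\geq1$ such that
$L_k\subset I+\fm^N=J_0$.

We take $J=J_0\cap L_{k-1}$. This is a proper ideal that contains $I$. It also contains a power of $\fm$,
because $\psi(L)\supset L^{[q]}$ for every ideal $L$. Finally, $\psi(J)=L_k\subset J_0\cap L_{k-1}=J$.
\end{proof}

\subsection{Limits of ideals}

\begin{Notation}\label{NotLimit}
We fix a nonprincipal ultrafilter on $\NN$. A property holds for \emph{almost all} $i$ if it holds on a
member of this ultrafilter. Given perfect fields $K_i$, let $K$ be their ultraproduct, which is perfect.
Let $R_i=K_i[[x_1,\ldots,x_n]]$ and $R=K[[x_1,\ldots,x_n]]$, with maximal ideals $\fm_i$ and $\fm$. Taking the
class of each coefficient defines a surjective ring homomorphism
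$$\prod_iR_i\to R,\qquad (g_i)\mapsto\ulim g_i.$$
For ideals $I_i\subset R_i$, we denote the image of $\prod_iI_i$ by $\ulim I_i$.
\end{Notation}

If $I_i=(g_{i1},\ldots,g_{iu})$, with $u$ independent of $i$, then $\ulim I_i$ is generated by the elements
$\ulim g_{i1},\ldots,\ulim g_{iu}$. In particular, a limit of standard ideals is either zero or standard.

\begin{Lemma}\label{Limits}
Let $I_i,J_i\subset R_i$ be ideals such that $\fm_i^N\subset J_i$ for a fixed $N$. Let $I=\ulim I_i$ and
$J=\ulim J_i$. Then:
\begin{itemize}
\item[\rm{(i)}] $\ulim g_i\in J$ if and only if $g_i\in J_i$ for almost all $i$;
\item[\rm{(ii)}] $\ulim J_i^{[q]}=J^{[q]}$ and $\ulim I_i^{[q]}\subset I^{[q]}$;
\item[\rm{(iii)}] $\init(I)\subset\init(I_i)$ for almost all $i$.
\end{itemize}
Moreover, every ideal of $R$ that contains $\fm^N$ is the limit of a sequence of ideals that contain $\fm_i^N$.
\end{Lemma}
\begin{proof}
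If $\ulim g_i=\ulim h_i$ with $h_i\in J_i$, then $g_i-h_i\in\fm_i^N$ for almost all $i$. This proves the
nontrivial implication in (i).

The ideals $J_i$ have a bounded number of generators, which gives the equality in (ii). Applying it to
$I_i+\fm_i^k$, we obtain $\ulim I_i^{[q]}\subset I^{[q]}+\fm^k$ for every $k$. The containment in (ii) follows
from Krull's Intersection Theorem.

Only finitely many exponents precede a given one. Hence, if $g=\ulim g_i\neq0$, then $\init(g_i)=\init(g)$ for
almost all $i$. This proves (iii), because $\init(I)$ is finitely generated.

For the last claim, we lift a finite set of generators and add $\fm_i^N$.
\end{proof}

\begin{Prop}\label{Semicontinuity}
Let $\fa_i\subset R_i$ be standard ideals such that $\fa=\ulim\fa_i$ is not zero. Then, for every rational
number $\alpha>0$,
$$\tau(\fa^{\alpha-\epsilon})\subset\ulim\tau(\fa_i^{\alpha-\epsilon}).$$
\end{Prop}
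\begin{proof}
Let $I=\ulim\tau(\fa_i^{\alpha-\epsilon})$. We first assume that $\alpha$ is as in Notation \ref{NotAlpha}. We
write $\sigma_i$, $\varphi_i$ and $\psi_i$ for the objects attached to $\fa_i$. We have
$\fa_i^r\sigma_i\subset\sigma_i^{[q]}$ by Lemma \ref{StableImage}. Then $\fa^rI\subset I^{[q]}$ by Lemma
\ref{Limits}(ii), that is, $\varphi(I)\subset I$.

Suppose that $\sigma\not\subset I$. By Lemma \ref{Certificate}, there is an $\fm$-primary ideal $J$ such that
$I+\psi(J)\subset J$. We write $J=\ulim J_i$, where $\fm_i^N\subset J_i$ for a fixed $N$. For almost all $i$,
the ideal $J_i$ is proper. For these $i$, we have $\sigma_i+\psi_i(J_i)\not\subset J_i$; otherwise, Lemma
\ref{Certificate} would give $\sigma_i\not\subset\sigma_i$. We choose $g_i\in\sigma_i+\psi_i(J_i)$ such that
$g_i\notin J_i$ for almost all $i$. Then $\ulim g_i\notin J$ by Lemma \ref{Limits}(i). On the other hand,
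$\ulim\psi_i(J_i)\subset\psi(J)$ by Lemma \ref{Limits}(ii), and so $\ulim g_i\in I+\psi(J)\subset J$. This
contradiction proves that $\sigma\subset I$.

For a general $\alpha$, we choose $Q$ such that $Q\alpha>n$ and the denominator of $Q\alpha$ is prime to $p$. By
the previous case, (T2) and Lemma \ref{Limits}(ii),
$$
\tau(\fa^{Q\alpha-\epsilon})\subset\ulim\tau(\fa_i^{Q\alpha-\epsilon})
\subset\ulim\bigl(\tau(\fa_i^{\alpha-\epsilon})^{[Q]}\bigr)\subset I^{[Q]}.
$$
Therefore, $\tau(\fa^{\alpha-\epsilon})=\tau(\fa^{Q\alpha-\epsilon})^{[1/Q]}\subset I$.
\end{proof}

\begin{Def}
The \emph{flag} of a standard ideal $\fa$ is the family of upper sets
$$\Lambda_\fa(\lambda)=\init(\tau(\fa^\lambda)),\qquad 0\leq\lambda\leq n.$$
We write $\Lambda_\fa\subset\Lambda_\fb$ if $\Lambda_\fa(\lambda)\subset\Lambda_\fb(\lambda)$ for every $\lambda$.
We write $\Lambda_\fa\sim_j\Lambda_\fb$ if the symmetric difference of $\Lambda_\fa(\lambda)$ and
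$\Lambda_\fb(\lambda)$ is $j$-small for every $\lambda$. The ideals $\fa$ and $\fb$ may be defined over different
fields.
\end{Def}

Each $\sim_j$ is an equivalence relation, and it implies $\sim_{j+1}$. The relation $\sim_0$ is equality, and any
two flags are related by $\sim_n$.

\begin{Prop}\label{LimitFlag}
Let $\fa_i\subset R_i$ be standard ideals, and let $\fm_i^s\subset J_i\subset\fm_i$. Suppose that the numbers
$t_i=c^{J_i}(\fa_i)$ converge to $t>0$. Let $\fa=\ulim\fa_i$ and $J=\ulim J_i$. Then $\fa$ is standard,
$\fm^s\subset J\subset\fm$ and $c^J(\fa)=t$. Moreover, $t\leq t_i$ and $\Lambda_\fa\subset\Lambda_{\fa_i}$ for
almost all $i$.
\end{Prop}
\begin{proof}
The containments $\fm^s\subset J\subset\fm$ are clear. Fix $q$. The ideals $J_i^{[q]}$ contain a power of $\fm_i$
that does not depend on $i$. By Lemma \ref{Limits}, for each $r$, we have $\fa^r\subset J^{[q]}$ if and only if
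$\fa_i^r\subset J_i^{[q]}$ for almost all $i$. Thus, $\nu^J_\fa(q)=\nu^{J_i}_{\fa_i}(q)$ for almost all $i$, and
(\ref{EqNu}) gives $|c^J(\fa)-t|\leq n/q$. Since $q$ is arbitrary, $c^J(\fa)=t$. In particular, $\fa\neq0$ and $t$
is rational.

By (T4), $\tau(\fa^{t-\epsilon})\not\subset J$. Proposition \ref{Semicontinuity} and Lemma \ref{Limits}(i) show
that $\tau(\fa_i^{t-\epsilon})\not\subset J_i$ for almost all $i$. For these $i$, we have $t\leq t_i$.

Finally, we choose rational numbers $0=\alpha_0<\alpha_1<\cdots<\alpha_u=n+1$ that include every $F$-jumping
number of $\fa$ in $(0,n+1]$. By Proposition \ref{Semicontinuity} and Lemma \ref{Limits}(iii), for almost all $i$
we have $\init(\tau(\fa^{\alpha_k-\epsilon}))\subset\init(\tau(\fa_i^{\alpha_k-\epsilon}))$ for $k=1,\ldots,u$. For
such an $i$ and $\lambda\in[\alpha_{k-1},\alpha_k)\cap[0,n]$, we obtain
\[
\Lambda_\fa(\lambda)=\init(\tau(\fa^{\alpha_k-\epsilon}))\subset\init(\tau(\fa_i^{\alpha_k-\epsilon}))
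\subset\Lambda_{\fa_i}(\lambda).\qedhere
\]
\end{proof}

\subsection{An ordinal invariant}

\begin{Def}
Let $\fa$ be a standard ideal and $j\in\NN$. We say that $\lambda>0$ is a \emph{$j$-jump} of $\fa$ if the module
$\tau(\fa^{\lambda-\epsilon})/\tau(\fa^\lambda)$ has dimension at least $j$.
\end{Def}

The $0$-jumps are the $F$-jumping numbers. By Remark \ref{RemSmall}, the $j$-jumps in $(0,n]$ are determined by the
flag of $\fa$.

\begin{Lemma}\label{Denominators}
Suppose that $\fa$ has at most $M$ $j$-jumps in $(0,n]$. Then every $j$-jump $\lambda$ of $\fa$ satisfies
$(p^b-p^a)\lambda\in\ZZ$ for some $0\leq a<b\leq M$.
\end{Lemma}
\begin{proof}
A number $\lambda$ is a $j$-jump if and only if it is an $F$-jumping number of $\fa R_\fp$ for some prime $\fp$ with
$\dim R/\fp\geq j$. In this case, (T2) shows that $p\lambda$ is an $F$-jumping number of $\fa R_\fp$. If $\lambda>n$,
then (T3) shows that $\lambda-1$ is one as well. Hence, the $j$-jumps are stable under multiplication by $p$, and they
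lie in at most $M$ classes modulo $\ZZ$. Two of the numbers $\lambda,p\lambda,\ldots,p^M\lambda$ must lie in the same
class.
\end{proof}

For $0\leq j<n$, let $H_j(\fa)$ be the set of $\sim_j$-classes of the flags $\Lambda_\fb$ such that
$$\Lambda_\fa\subset\Lambda_\fb\quad\hbox{and}\quad\Lambda_\fa\sim_{j+1}\Lambda_\fb.$$

\begin{Prop}\label{FiniteH}
The set $H_j(\fa)$ is finite.
\end{Prop}
\begin{proof}
By (T5), there are only finitely many sets $\Lambda_\fa(\lambda)$. We choose finitely many generators for each of them,
and an integer $D$ that exceeds all the coordinates of these generators. A \emph{cell} is a product of $n$ sets taken
from the list
$$\{0\},\ \{1\},\ \ldots,\ \{D-1\},\ \{D,D+1,\ldots\}.$$
Its \emph{dimension} is the number of infinite factors. There are $M=(D+1)^n$ cells, and they partition $\NN^n$. Each
$\Lambda_\fa(\lambda)$ is a union of cells. If an upper set $U$ meets a cell $C$ of dimension $d$, then $U\cap C$
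contains a translate of $C$. In this case, $C\setminus U$ is $d$-small, and $C\cap U$ is not $d$-small.

Let $\fb$ be a standard ideal such that $\Lambda_\fa\subset\Lambda_\fb$ and $\Lambda_\fa\sim_{j+1}\Lambda_\fb$. Let
$\Sigma(\lambda)$ be the set of cells of dimension at least $j$ that meet $\Lambda_\fb(\lambda)$, and take
$C\in\Sigma(\lambda)$. If $\dim C>j$, then $C\cap\Lambda_\fb(\lambda)$ is not $(j+1)$-small. Hence, $C$ meets
$\Lambda_\fa(\lambda)$, and so $C\subset\Lambda_\fa(\lambda)\subset\Lambda_\fb(\lambda)$. If $\dim C=j$, then
$C\setminus\Lambda_\fb(\lambda)$ is $j$-small. The cells of dimension less than $j$ are themselves $j$-small. Therefore,
$\Lambda_\fb(\lambda)$ differs from the union of the cells in $\Sigma(\lambda)$ by a $j$-small set.

It follows that the function $\Sigma$ determines the $\sim_j$-class of $\Lambda_\fb$. This function is a decreasing,
right-continuous step function on $[0,n]$. By Remark \ref{RemSmall}, it changes exactly at the $j$-jumps of $\fb$. Thus,
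$\fb$ has at most $M$ $j$-jumps in $(0,n]$. By Lemma \ref{Denominators}, they belong to a finite set that depends only on
$M$, $n$ and $p$. Hence, there are finitely many possibilities for $\Sigma$.
\end{proof}

\begin{Def}
Let $\fa$ be a standard ideal, and let $h_j(\fa)$ be the cardinality of $H_j(\fa)$. We define
$$\rho(\fa)=\omega^{n-2}\cdot h_{n-1}(\fa)+\cdots+\omega\cdot h_2(\fa)+h_1(\fa).$$
If $n=1$, this sum is $0$. In every case, $\rho(\fa)<\omega^{n-1}$.
\end{Def}

\begin{Lemma}\label{Drop}
If $\Lambda_\fa\subset\Lambda_\fb$ and $\Lambda_\fa\not\sim_1\Lambda_\fb$, then $\rho(\fb)<\rho(\fa)$.
\end{Lemma}
\begin{proof}
Let $j$ be the largest integer such that $\Lambda_\fa\not\sim_j\Lambda_\fb$. We have $1\leq j\leq n-1$. If $j\leq k<n$,
then $\Lambda_\fa\sim_{k+1}\Lambda_\fb$, and so $H_k(\fb)\subset H_k(\fa)$. The class of $\Lambda_\fa$ belongs to
$H_j(\fa)$. It does not belong to $H_j(\fb)$, because $\Lambda_\fa\subset\Lambda_\fb\subset\Lambda$ and
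$\Lambda_\fa\sim_j\Lambda$ would imply $\Lambda_\fa\sim_j\Lambda_\fb$. Thus, $h_k(\fb)\leq h_k(\fa)$ for $k>j$, and
$h_j(\fb)<h_j(\fa)$.
\end{proof}

\begin{Teo}\label{UpperBound}
The set $\cJ_{n,s}\cup\{0\}$ is compact, and it has no strictly increasing sequence. If $\beta$ is a countable ordinal and
$t>0$ belongs to $\cJ_{n,s}^{(\beta)}$, then $t=c^J(\fa)$ for a standard ideal $\fa$ with $\rho(\fa)\geq\beta$ and an ideal
$\fm^s\subset J\subset\fm$. In particular, $\cJ_{n,s}^{(\omega^{n-1})}\subset\{0\}$.
\end{Teo}
\begin{proof}
The first claim follows from Remark \ref{RemStandard} and Proposition \ref{LimitFlag}. It gives the case $\beta=0$ of the
second claim, and we continue by induction on $\beta$.

Let $\beta>0$. We choose ordinals $\beta_0\leq\beta_1\leq\cdots$, smaller than $\beta$, such that $\sup(\beta_i+1)=\beta$.
Since $t$ is an accumulation point of every $\cJ_{n,s}^{(\beta_i)}$, there are pairwise distinct positive numbers
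$t_i\in\cJ_{n,s}^{(\beta_i)}$ that converge to $t$. By induction, $t_i=c^{J_i}(\fa_i)$ with $\rho(\fa_i)\geq\beta_i$. Let
$\fa$ and $J$ be the limits in Proposition \ref{LimitFlag}. Then $t=c^J(\fa)$, and $\Lambda_\fa\subset\Lambda_{\fa_i}$ for
infinitely many $i$.

Among these indices, consider those for which $\Lambda_\fa\sim_1\Lambda_{\fa_i}$. The corresponding flags belong to the
finite set $H_0(\fa)$, so the number of $F$-jumping numbers of $\fa_i$ in $(0,n]$ is bounded. By (T4) and Lemma
\ref{Denominators}, the corresponding $t_i$ have bounded denominators. As the $t_i$ are bounded and distinct, there are only
finitely many such indices.

Therefore, Lemma \ref{Drop} gives $\rho(\fa)>\rho(\fa_i)\geq\beta_i$ for infinitely many $i$. Hence, $\rho(\fa)\geq\beta$.
The last claim follows because $\rho(\fa)<\omega^{n-1}$.
\end{proof}

\section{Thresholds of transfinite order}\label{SecLower}

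In this section we prove that $0\in\cP_n^{(\omega^{n-1})}$, and we complete the proof of Theorem \ref{MainType}. The
intermediate steps involve power series with fractional exponents, so we keep track of their denominators.

\begin{Notation}
Let $K$ be a perfect field of characteristic $p$. Let $R=K[[x_1,\ldots,x_n]]$, and let
$$P=\bigcup_qK[[x_1^{1/q},\ldots,x_n^{1/q}]]$$
be its perfect closure. This is a local ring, and it is faithfully flat over $R$. We set $\fn=(x_1,\ldots,x_n)P$. Given a tuple
$\ell=(\ell_1,\ldots,\ell_i)$ of powers of $p$, where $0\leq i\leq n$, we consider the subring
$$R_\ell=K[[x_1^{1/\ell_1},\ldots,x_i^{1/\ell_i},x_{i+1},\ldots,x_n]],$$
with the topology defined by its maximal ideal. The empty tuple gives $R$.
\end{Notation}

\subsection{The order of accumulation at a power series}

For a nonunit $f\in P$, we set
$$c(f)=\sup\{t\in\ZZ[1/p]\mid t\geq0\hbox{ and }f^t\notin\fn\},$$
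with the convention that $f^0=1$. If $f\in R$, then $c(f)=\fpt(f)$.

\begin{Def}
We define subsets $X_\beta(R_\ell)$ of the maximal ideal of $R_\ell$ by induction on the ordinal $\beta$. A nonunit $f$
belongs to $X_\beta(R_\ell)$ if, for every $\gamma<\beta$, every neighborhood of $f$ contains an element
$g\in X_\gamma(R_\ell)$ such that $c(g)\neq c(f)$.
\end{Def}

The set $X_0(R_\ell)$ is the maximal ideal. The sets $X_\beta(R_\ell)$ decrease with $\beta$, and
$X_\beta(R_\ell)=\bigcap_{\gamma<\beta}X_\gamma(R_\ell)$ if $\beta$ is a limit ordinal.

\begin{Rem}\label{RemDerived}
By (\ref{EqNu}), two nonunits of $R$ that agree modulo $\fm^{[q]}$ have $F$-pure thresholds that differ by at most $1/q$.
Thus, $\fpt$ is continuous. By induction on $\beta$, it follows that $\fpt(f)\in\cT_n^{(\beta)}$ for every
$f\in X_\beta(R)$. If $K=\FF_p$, then $\fpt(f)\in\cP_n^{(\beta)}$, because the nonzero polynomials are dense in $R$.
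\end{Rem}

\begin{Lemma}\label{Transfer}
Let $\theta$ be an automorphism of $P$ such that $\theta(R_{\ell'})\subset R_\ell$. Let $g\in R_{\ell'}$ be a nonunit, and
suppose that
$$(\fn^{[Q]}:\theta(g)^N)=\theta(\fn)$$
for some $Q\geq1$ and $N\in\NN$. Then $c(\theta(g))=(N+c(g))/Q$. Moreover, if $g\in X_\beta(R_{\ell'})$, then
$\theta(g)\in X_\beta(R_\ell)$.
\end{Lemma}
\begin{proof}
Let $f=\theta(g)$, and let $t\geq0$ be in $\ZZ[1/p]$. Since $P$ is perfect,
$$
f^{(N+t)/Q}\notin\fn\iff f^{N+t}\notin\fn^{[Q]}\iff f^t\notin\theta(\fn)\iff g^t\notin\fn.
$$
These conditions hold for $t=0$, and the formula follows.

The map $\theta:R_{\ell'}\to R_\ell$ is local, and so it is continuous. The hypothesis depends only on the class of
$\theta(g)$ modulo $\fn^{[Q]}$. Therefore, it holds on an open neighborhood $U$ of $g$. By the formula, if $g',g''\in U$ and
$c(g')\neq c(g'')$, then $c(\theta(g'))\neq c(\theta(g''))$. An induction on $\beta$ now gives
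$\theta(U\cap X_\beta(R_{\ell'}))\subset X_\beta(R_\ell)$.
\end{proof}

\subsection{Templates}

Let $0\leq i<n$, and let $w$ be a new variable. We write $x$ for $x_1,\ldots,x_i$, and $z$ for $x_{i+1}$. We consider nonunits
$$\Phi(x,w)\in K[[x_1^{1/\ell_1},\ldots,x_i^{1/\ell_i},w^{1/m}]],$$
where $m$ is also a power of $p$. We say that such a $\Phi$ has \emph{depth} $i$ and \emph{denominators} $(\ell,m)$. We note
that $\Phi(x,0)\in R_\ell$ and $\Phi(x,z)\in R_{(\ell,m)}$.

\begin{Def}
Let $Q>1$, and let $b$ be an integer such that $0\leq b<Q$. We say that $(Q,b)$ is a \emph{block} of $\Phi$, with exponent
$N\in\NN$, if there is a unit $u$ such that
$$
\Phi^N\equiv u\,(x_1\cdots x_i)^{Q-1}w^b\mod (x_1^Q,\ldots,x_i^Q,w^{b+1}).
$$
We say that $\Phi$ is a \emph{template} if it has blocks $(Q,0)$ and $(Q,b)$ for some $Q$ and some $b>0$.
\end{Def}

\begin{Lemma}\label{Concatenate}
Let $(Q,b)$ and $(Q',b')$ be blocks of $\Phi$, with exponents $N$ and $N'$. Then $(QQ',bQ'+b')$ is a block of $\Phi$, with
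exponent $NQ'+N'$.
\end{Lemma}
\begin{proof}
Let $L=(x_1^{QQ'},\ldots,x_i^{QQ'},w^{bQ'+b'+1})$. We raise the first congruence to the power $Q'$. Since
$(b+1)Q'\geq bQ'+b'+1$, we find that $\Phi^{NQ'}$ is congruent modulo $L$ to a unit multiple of the monomial
$(x_1\cdots x_i)^{(Q-1)Q'}w^{bQ'}$. This monomial multiplies $(x_1^{Q'},\ldots,x_i^{Q'},w^{b'+1})$ into $L$. The result
follows after multiplying by $\Phi^{N'}$.
\end{proof}

\begin{Lemma}\label{OneStep}
Let $\Phi$ be a template with denominators $(\ell,m)$. If $\Phi(x,z)\in X_\beta(R_{(\ell,m)})$, then
$\Phi(x,0)\in X_{\beta+1}(R_\ell)$.
\end{Lemma}
\begin{proof}
Let $f=\Phi(x,0)$ and $g=\Phi(x,z)$. Let $(Q,0)$ and $(Q,b)$ be blocks with exponents $N$ and $N'$, where $b>0$. By Lemma
\ref{Concatenate}, $(Q^r,0)$ is a block with exponent $N_r=N\frac{Q^r-1}{Q-1}$.

Let $\theta_r$ be the automorphism of $P$ that fixes $K$ and $x_1,\ldots,x_i$, and that raises the other variables to the power
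$Q^r$. We take $r$ large enough that $Q^r\geq m$, so that $\theta_r(R_{(\ell,m)})\subset R_\ell$. Let
$f_r=\theta_r(g)=\Phi(x,z^{Q^r})$. Both $f_r^{N_r}$ and $f^{N_r}$ are unit multiples of $(x_1\cdots x_i)^{Q^r-1}$ modulo
$\fn^{[Q^r]}$. Hence,
$$
(\fn^{[Q^r]}:f_r^{N_r})=(\fn^{[Q^r]}:f^{N_r})=(x_1,\ldots,x_i,x_{i+1}^{Q^r},\ldots,x_n^{Q^r})P=\theta_r(\fn).
$$
We apply Lemma \ref{Transfer} to $g$, and also to $f=\theta_r(f)$. We obtain $f_r\in X_\beta(R_\ell)$, and
$$
c(f_r)=\frac{N_r+c(g)}{Q^r},\qquad c(f)=\frac{N_r+c(f)}{Q^r}.
$$
In particular, $c(f)=\frac{N}{Q-1}$. The sequence $f_r$ converges to $f$ in $R_\ell$, so it suffices to prove that $c(g)>c(f)$.

Setting $w=0$ in the two blocks, we have $f^N\notin\fn^{[Q]}$ and $f^{N'}\in\fn^{[Q]}$. Thus, $N'>N$. Concatenating $r$ copies of
$(Q,b)$ gives a block $(Q^r,b_r)$ with exponent $N'_r=N'\frac{Q^r-1}{Q-1}$. Since $b_r<Q^r$, we have
$g^{N'_r}\notin\fn^{[Q^r]}$. Letting $r$ grow, we conclude that $c(g)\geq\frac{N'}{Q-1}>c(f)$.
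\end{proof}

\begin{Lemma}\label{NewTemplates}
Let $\Phi$ be a template of depth $i\leq n-2$. Then there is a number $a\in\ZZ[1/p]$, with $a\geq1$, such that:
\begin{itemize}
\item[\rm{(i)}] $\Phi(x,w^a)$ is a template of depth $i$;
\item[\rm{(ii)}] $\Psi(x,z,w)=\Phi(x,z^a+w)$ is a template of depth $i+1$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $(Q,0)$ and $(Q,b)$ be blocks of $\Phi$, with $b>0$. We choose $r\geq2$ such that the largest divisor of $b$ that is prime to
$p$ divides $Q^r-1$. We set
$$a=\frac{Q^r-1}{b}\in\ZZ[1/p]\quad\hbox{and}\quad b'=bQ^{r-1}.$$
Since $b\leq Q-1$, we have $a>Q$ and $0<b'<Q^r$. By Lemma \ref{Concatenate}, $\Phi$ has the blocks
$$(Q^r,0),\qquad (Q^r,b),\qquad (Q^r,b'+b).$$

We replace $w$ by $w^a$ in the first two blocks. Since $a\geq 1$ and $ab=Q^r-1$, we obtain the blocks $(Q^r,0)$ and $(Q^r,Q^r-1)$
of $\Phi(x,w^a)$. This proves (i).

For (ii), let $v=z^a+w$. As $b$ is an integer,
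\begin{equation}\label{EqV}
v^b\equiv z^{Q^r-1}\quad\hbox{and}\quad v^{b+1}\equiv0\mod (z^{Q^r},w).
\end{equation}
Replacing $w$ by $v$ in the block $(Q^r,b)$, we find that $(Q^r,0)$ is a block of $\Psi$. In addition,
$v^{Q^{r-1}}=z^{aQ^{r-1}}+w^{Q^{r-1}}$, and $aQ^{r-1}>Q^r$. Hence, $v^{b'}\equiv w^{b'}$ modulo $z^{Q^r}$. Together with
(\ref{EqV}), this gives
$$
v^{b'+b}\equiv z^{Q^r-1}w^{b'}\quad\hbox{and}\quad v^{b'+b+1}\equiv0\mod (z^{Q^r},w^{b'+1}).
$$
Replacing $w$ by $v$ in the block $(Q^r,b'+b)$, we find that $(Q^r,b')$ is a block of $\Psi$.
\end{proof}

\begin{Prop}\label{LowerBound}
Let $\Phi$ be a template of depth $i<n$ with denominators $(\ell,m)$. If $\Phi(x,z)\in X_\beta(R_{(\ell,m)})$, then
$$\Phi(x,0)\in X_{\beta+\omega^{n-i-1}}(R_\ell).$$
\end{Prop}
\begin{proof}
We use descending induction on $i$. The case $i=n-1$ is Lemma \ref{OneStep}.

Let $i\leq n-2$ and $y=x_{i+2}$. We take $a$ and $\Psi$ as in Lemma \ref{NewTemplates}, and we set $\Phi_1(x,w)=\Phi(x,w^a)$. Let
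$m_1$ be a power of $p$ such that $am_1/m$ is an integer. Then $\Phi_1$ has denominators $(\ell,m_1)$. Moreover, $\Psi$ has
denominators $(\ell,m_1,m)$, because $(z^a+w)^{1/m}=z^{a/m}+w^{1/m}$.

Let $\theta$ be the $K$-automorphism of $P$ given by
$$\theta(z)=z^a+y,\qquad\theta(y)=z,$$
which fixes the other variables. Its inverse sends $z$ to $y$, and $y$ to $z-y^a$. We have
$\theta(R_{(\ell,m)})\subset R_{(\ell,m_1,m)}$, and $\theta(\fn)=\fn$ because $a\geq1$. By Lemma \ref{Transfer}, with $Q=1$ and
$N=0$,
$$\Psi(x,z,y)=\theta(\Phi(x,z))\in X_\beta(R_{(\ell,m_1,m)}).$$
We apply the induction hypothesis to $\Psi$, and we obtain
$$\Phi_1(x,z)=\Psi(x,z,0)\in X_{\beta+\omega^{n-i-2}}(R_{(\ell,m_1)}).$$

Now $\Phi_1$ is again a template of depth $i$, and $\Phi_1(x,0)=\Phi(x,0)$. We can therefore repeat the argument. For every
$k\geq1$, this produces a template $\Phi_k$ of depth $i$, with denominators $(\ell,m_k)$, such that
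$$\Phi_k(x,0)=\Phi(x,0)\quad\hbox{and}\quad\Phi_k(x,z)\in X_{\beta+\omega^{n-i-2}\cdot k}(R_{(\ell,m_k)}).$$
By Lemma \ref{OneStep}, $\Phi(x,0)\in X_{\beta+\omega^{n-i-2}\cdot k}(R_\ell)$ for every $k$. The supremum of these ordinals is
$\beta+\omega^{n-i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainType}]
Let $K=\FF_p$. The series $\Phi=w$ is a template of depth $0$: it has the blocks $(p,0)$ and $(p,1)$, with exponents $0$ and $1$.
Proposition \ref{LowerBound}, with $\beta=0$, shows that the zero series belongs to $X_{\omega^{n-1}}(R)$. Then
$0\in\cP_n^{(\omega^{n-1})}$ by Remark \ref{RemDerived}.

Since $\cP_n\subset T\subset\cJ_{n,s}$, Theorem \ref{UpperBound} gives $T^{(\omega^{n-1})}=\{0\}$. It also shows that $T$ is
bounded, and that its closure has no strictly increasing sequence. The order type is then given by Lemma \ref{OrderType}.
\end{proof}

\subsection{Examples}

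For plane curves, accumulation points of every finite order can be written down explicitly.

\begin{Ex}\label{ExCurves}
Let $a\geq2$ be an integer prime to $p$, and let $k\geq1$. Let $Q_1,\ldots,Q_k$ be powers of $p$ that are larger than $a^2$ and
congruent to $1$ modulo $a^k$. We define polynomials in $\FF_p[x,y]$ by
$$h_{-1}=y,\qquad h_0=x,\qquad h_j=h_{j-1}^a+h_{j-2}^{Q_j}.$$
We claim that
$$
\fpt(h_k)=\frac{1}{a^k}+(a-1)\left(\frac{1}{a^kQ_1}+\frac{1}{a^{k-1}Q_1Q_2}+\cdots+\frac{1}{aQ_1\cdots Q_k}\right).
$$
Indeed, since $Q_j>a^2$, each $h_j$ with $j\geq0$ is a unit multiple of $x^{a^j}$ modulo $y^{Q_1}$. Hence, for $N=(Q_1-1)/a^k$, we
have $(\fn^{[Q_1]}:h_k^N)=(x,y^{Q_1})P$. This ideal is $\theta(\fn)$, where $\theta(x)=x^a+y^{Q_1}$ and $\theta(y)=x$. In addition,
$h_k=\theta(h'_{k-1})$, where $h'_{k-1}$ is defined in the same way from $Q_2,\ldots,Q_k$. Lemma \ref{Transfer} gives
$\fpt(h_k)=(N+\fpt(h'_{k-1}))/Q_1$, and the claim follows by induction from $\fpt(x)=1$.

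Letting $Q_k,Q_{k-1},\ldots,Q_1$ tend to infinity in this order, we see that $1/a^k\in\cP_2^{(k)}$.
\end{Ex}

\begin{Ex}
Take $p=5$ and $a=k=2$ in Example \ref{ExCurves}. For all $e_1,e_2\geq1$,
$$
\fpt\left((x^2+y^{5^{e_1}})^2+x^{5^{e_2}}\right)=\frac14+\frac{1}{4\cdot5^{e_1}}+\frac{1}{2\cdot5^{e_1+e_2}}.
$$
For $e_1=1$, these thresholds decrease from $\frac{8}{25}$ to the limit $\frac{3}{10}$, which does not belong to
$\cT_1=\{1,\frac12,\frac13,\ldots\}$. As $e_1$ grows, these limits in turn decrease to $\frac14$.
\end{Ex}

\section{Further consequences}\label{SecFurther}

We first compare the derived sets of $\cT_n$ with the thresholds in lower dimension.

\begin{Cor}\label{SelfSimilar}
Let $n\geq2$ and $\beta<\omega^{n-1}$. Then the positive elements of $\cT_n^{(\beta)}$ have order type $\omega^{\omega^{n-1}}$, and
$\cT_n^{(\beta)}$ is homeomorphic to the closure of $\cT_n$. In particular, $\cT_n^{(\beta)}$ is not contained in
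$\cJ_{n-1,s}\cup\{0\}$ for any $s$.
\end{Cor}
\begin{proof}
Let $T$ be the set of positive elements of $\cT_n^{(\beta)}$. Its closure is $\cT_n^{(\beta)}$, because $0\in\cT_n^{(\beta+1)}$.
Since $\beta+\omega^{n-1}=\omega^{n-1}$, Theorem \ref{MainType} gives $T^{(\omega^{n-1})}=\{0\}$. The first two claims follow from
Lemma \ref{OrderType}. The last one holds because $\cJ_{n-1,s}$ has the smaller type $\omega^{\omega^{n-2}}$.
\end{proof}

We now construct templates from thresholds whose denominator is prime to $p$. The next lemma is the usual passage to the generic
point of a center of $F$-purity, and we include a proof.

\begin{Lemma}\label{Socle}
Let $t=\frac{N}{Q-1}$ be an element of $\cT_d$, where $N\in\NN$. Then there are a perfect field $K$, an integer $1\leq i\leq d$, and
a nonunit $f\in K[[x_1,\ldots,x_i]]$ such that $\fpt(f)=t$ and
$$f^N\equiv u\,(x_1\cdots x_i)^{Q-1}\mod(x_1^Q,\ldots,x_i^Q)$$
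for a unit $u$.
\end{Lemma}
\begin{proof}
As in Remark \ref{RemStandard}, $t=\fpt(f)$ for a power series $f$ in $d$ variables over a perfect field. We localize at a minimal
prime of $\tau(f^t)$. By (T1) and (T4), we obtain an $F$-finite regular local ring $(S,\fp)$, of some dimension $1\leq i\leq d$, in
which $\fpt(f)=t$ and $\tau=\tau(f^t)$ is $\fp$-primary.

Since $N/Q<t$, we have $f^N\notin\fp^{[Q]}$ by (\ref{EqNu}). Since $N+t=Qt$, properties (T3) and (T2) give
$f^N\tau\subset\tau(f^{Qt})\subset\tau^{[Q]}$. Suppose that $h^Q\in\tau$. Then $f^N\in(\tau^{[Q]}:h^Q)=(\tau:h)^{[Q]}$, so
$(\tau:h)\not\subset\fp$, and $h\in\tau$. Hence, $\tau$ is radical, and $\tau=\fp$.

We have shown that $(\fp^{[Q]}:f^N)=\fp$. This equality and the value of $\fpt(f)$ are preserved by a flat local extension
$S\to K[[x_1,\ldots,x_i]]$ as in Remark \ref{RemStandard}. There, the equality says that $f^N$ generates the socle modulo
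$(x_1^Q,\ldots,x_i^Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainPoints}]
We write $t=\frac{N}{Q-1}$, and we take $f$ and $i$ as in Lemma \ref{Socle}. Let $\Phi=f+w$ and $b=Q-1-N$. We have $b>0$ because
$t<1$. The pair $(Q,0)$ is a block of $\Phi$, with exponent $N$. In addition,
$$\Phi^{Q-1}=\sum_{j=0}^{Q-1}(-1)^jf^jw^{Q-1-j}.$$
The terms with $j>N$ belong to $(x_1^Q,\ldots,x_i^Q)$, and the terms with $j<N$ belong to $(w^{b+1})$. Thus, $(Q,b)$ is also a block,
and $\Phi$ is a template of depth $i$ whose denominators are all equal to $1$.

By Proposition \ref{LowerBound}, $f\in X_{\omega^{n-i-1}}(R)$, where $R=K[[x_1,\ldots,x_n]]$. Since $i\leq d$, Remark
\ref{RemDerived} gives $t=\fpt(f)\in\cT_n^{(\omega^{n-d-1})}$.
\end{proof}

\begin{thebibliography}{dFEM10}

\bibitem[AP04]{AP}
M.~Aschenbrenner and W.~Y. Pong,
\emph{Orderings of monomial ideals},
Fund. Math. \textbf{181} (2004), 27--74.

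\bibitem[BMS08]{BMS-MMJ}
M.~Blickle, M.~Musta\c{t}\u{a} and K.~E. Smith,
\emph{Discreteness and rationality of $F$-thresholds},
Michigan Math. J. \textbf{57} (2008), 43--61.

\bibitem[BMS09]{BMS-Hyp}
M.~Blickle, M.~Musta\c{t}\u{a} and K.~E. Smith,
\emph{$F$-thresholds of hypersurfaces},
Trans. Amer. Math. Soc. \textbf{361} (2009), 6549--6565.

\bibitem[Che43]{Che}
C.~Chevalley,
\emph{On the theory of local rings},
Ann. of Math. (2) \textbf{44} (1943), 690--708.

\bibitem[dFEM10]{dFEM}
T.~de~Fernex, L.~Ein and M.~Musta\c{t}\u{a},
\emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties},
Duke Math. J. \textbf{152} (2010), 93--114.

\bibitem[dFM09]{dFM}
T.~de~Fernex and M.~Musta\c{t}\u{a},
\emph{Limits of log canonical thresholds},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 491--515.

\bibitem[HMX14]{HMX}
C.~D. Hacon, J.~McKernan and C.~Xu,
\emph{ACC for log canonical thresholds},
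Ann. of Math. (2) \textbf{180} (2014), 523--571.

\bibitem[HY03]{HY}
N.~Hara and K.~Yoshida,
\emph{A generalization of tight closure and multiplier ideals},
Trans. Amer. Math. Soc. \textbf{355} (2003), 3143--3174.

\bibitem[Her15]{Her}
D.~J. Hern\'andez,
\emph{$F$-invariants of diagonal hypersurfaces},
Proc. Amer. Math. Soc. \textbf{143} (2015), 87--104.

\bibitem[HNW18]{HNW}
D.~J. Hern\'andez, L.~N\'u\~nez-Betancourt and E.~E. Witt,
\emph{Local $\fm$-adic constancy of $F$-pure thresholds and test ideals},
Math. Proc. Cambridge Philos. Soc. \textbf{164} (2018), 285--295.

\bibitem[Kol08]{Kol}
J.~Koll\'ar,
\emph{Which powers of holomorphic functions are integrable?},
preprint, arXiv:0805.0756.

\bibitem[Lyu97]{Lyu}
G.~Lyubeznik,
\emph{$F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$},
J. Reine Angew. Math. \textbf{491} (1997), 65--130.

\bibitem[MTW05]{MTW}
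M.~Musta\c{t}\u{a}, S.~Takagi and K.-i. Watanabe,
\emph{$F$-thresholds and Bernstein--Sato polynomials},
European Congress of Mathematics, Eur. Math. Soc., Z\"urich, 2005, 341--364.

\bibitem[NP13]{NP}
L.~N\'u\~nez-Betancourt and F.~P\'erez,
\emph{$F$-jumping and $F$-Jacobian ideals for hypersurfaces},
arXiv preprint, February 2013.

\bibitem[Sat19]{SatoACC}
K.~Sato,
\emph{Ascending chain condition for $F$-pure thresholds on a fixed strongly $F$-regular germ},
Compos. Math. \textbf{155} (2019), 1194--1223.

\bibitem[Sat23]{SatoAcc}
K.~Sato,
\emph{On accumulation points of $F$-pure thresholds on regular local rings},
J. Algebra \textbf{622} (2023), 614--635.

\bibitem[ST14]{ST}
K.~Schwede and K.~Tucker,
\emph{Test ideals of non-principal ideals: computations, jumping numbers, alterations and division theorems},
J. Math. Pures Appl. (9) \textbf{102} (2014), 891--929.

\bibitem[TW04]{TW}
S.~Takagi and K.-i. Watanabe,
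\emph{On $F$-pure thresholds},
J. Algebra \textbf{282} (2004), 278--297.

\end{thebibliography}

\end{document}
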